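\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hcentering,vcentering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{algorithm}{Algorithm}
\newtheorem{remark}{Remark}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title{Shortest paths in directed graphs and hypergraphs\\ with almost linearly many comparisons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the distances from a source in a directed graph with $n$ nodes, $m$ edges and arbitrary nonnegative real weights can be found deterministically with $O(m(\log\log n)^2)$ comparisons and $O(m\log\log n)$ additions. The method extends to shortest hyperpaths and min-max games. It combines a set oriented coarsening of Dijkstra's queue with a prediction game. The bounds count operations on the weights; the combinatorial bookkeeping takes exponential time.
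\end{abstract}

\section{Introduction}

Algorithms for shortest paths with real weights are usually studied in the comparison-addition model, in which weights can only be added and compared. Dijkstra's method \cite{Dijkstra} with Fibonacci heaps \cite{FT} uses $O(m+n\log n)$ such operations. It applies to much more than sums of edge weights, in particular to Knuth's grammar problem \cite{Knuth} and to directed hypergraphs \cite{Gallo}. Its drawback is that it sorts the nodes by distance. It is optimal if this order is part of the output \cite{HHRTT}, but the number of operations needed for the distances alone is unknown. Pettie \cite{Pettie04} proved that algorithms of hierarchy type also need $\Omega(n\log n)$ operations on some sparse directed graphs.

The first improvement for general directed graphs was the $O(m\log^{2/3}n)$ algorithm of Duan, Mao, Mao, Shu and Yin \cite{DMMSY}. In \cite{DMSY} this was lowered to $O(m\sqrt{\log n}+\sqrt{mn\log n\log\log n})$, and in \cite{GZ} to $O(n\sqrt{\log n}(\log\log n)^{1/4})$ for $m=O(n)$. These are running times. They are also the best bounds known to us for directed graphs when only comparisons and additions are counted. This count was studied for the all-pairs problem by Fredman \cite{Fredman76a} and Pettie \cite{Pettie02}; for a single source see \cite{Cai}. Undirected graphs are treated in \cite{PR,KR}. The recent preprint \cite{GH} announces near-linear bounds for ordinary shortest paths, and we make no quantitative comparison with it. For Knuth's problem we know of no bound below that of Dijkstra's method.

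In the present paper we settle the question whether some positive power of $\log n$ per edge is inherent in the comparison-addition complexity of the directed problem. It is not: $O(m(\log\log n)^2)$ operations suffice, without randomization and without any assumption on the range of the weights. The proof does not use additivity, and it gives the same bound for Knuth's problem with rules of bounded arity. We stress that this is a bound on the depth of a decision tree. It rules out lower bounds of the form $m(\log n)^{\varepsilon}$ obtained by counting comparisons and additions, but it does not give a faster program.

Our method has parallels in the work of Gr\"une and Junge \cite{GJ} on perturbed control systems. They replace a set of states by one cell that carries the infimum of the values in it, which gives a lower bound. They also treat what the coarse description omits as the move of an opponent. Our variant of Dijkstra's method has two similar features. Small sets of nodes are represented by their least tentative value. Of this value we usually record only a lower bound, taken from a coarse partition of the value axis. The lower bound is selected by a strategy in a game whose opponent chooses the outcomes of the comparisons.

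Two ingredients come from earlier work. Small local Dijkstra searches that merge on contact are used in \cite{DMSY}. The idea of choosing comparisons by weighing all remaining possibilities goes back to Fredman \cite{Fredman76b}, and our weight update is a one-sided rule of the kind used in online learning \cite{Littlestone,HLL}. The new observation is that the information needed to keep local searches from repeating each other's work takes only $O(\log\log n)$ bits per step. It can therefore be learned during the computation.

Section~\ref{sec:problem} states the problem, and Section~\ref{sec:game} treats the prediction game. The algorithm is constructed in Section~\ref{sec:algorithm}. Section~\ref{sec:analysis} contains its analysis and the main theorem, which is applied to graphs and games in Section~\ref{sec:applications}. Logarithms are to base two.

\section{Problem formulation}\label{sec:problem}

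Let $\Lambda$ be a totally ordered set of \emph{values}, and fix an integer $\kappa\ge1$. We are given $m$ \emph{rules} on a finite set of nodes. A rule $e$ has a \emph{head} node, a list of $k$ \emph{tail} nodes with $0\le k\le\kappa$, and a function $f_e:\Lambda^k\to\Lambda$. For $k=0$ this function is a constant. Following \cite{Knuth}, we assume that $f_e$ is nondecreasing in each argument and that
\begin{equation}\label{eq:superior}
 f_e(x_1,\dots,x_k)\ge x_i,\qquad i=1,\dots,k.
\end{equation}
\emph{Derivable} values are defined inductively: if $x_1,\dots,x_k$ are derivable at the respective tails of $e$, then $f_e(x_1,\dots,x_k)$ is derivable at its head. The task is to find the least derivable value $V(y)$ at every node $y$, with $V(y)=\infty$ if there is none.

An algorithm knows the heads and tails of all rules. It may \emph{evaluate} a function $f_e$ at values already computed, and it may \emph{compare} two such values. Only these operations are counted. Ordinary shortest paths arise from the constant $0$ at the source and one rule $f_e(x)=x+w_e$ for each edge, so that an evaluation is an addition.

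By the reduction in the appendix we may assume that there are $N=O(m)$ nodes, and that each is the head of at most two rules and a tail of at most two rules. By adding isolated nodes we may also assume that $N$ exceeds any given constant.

\section{A prediction game}\label{sec:game}

Our algorithm will repeatedly look for a lower bound on a value in a sorted list, and it cannot afford binary search. We study this task separately.

In each round of the game, an opponent presents a value $x$ and a sorted list $g_1\le\dots\le g_p$, which may be empty. Both may change arbitrarily between rounds. An index $j\in\{0,\dots,p\}$ is \emph{admissible} if $j=0$ or $g_j\le x$. Each of $2^\ell$ \emph{experts} names an index, and the player must then return an admissible one. An expert is \emph{sound} if it names only admissible indices. A round is \emph{missed}, with respect to a given expert, if the player returns a smaller index than that expert named.

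We assume that one expert always names $0$. Every expert has a weight, initially $1$. Put $q=1/500$.

\begin{algorithm}\textsc{Predict}$(x;g_1,\dots,g_p)$
\upshape
\begin{tabbing}
100\=mm\=mm\=\kill
1\>let $j$ be the largest index such that the experts naming an index $\ge j$\\
 \>\>have at least the fraction $q$ of the total weight\\
2\>if $j\ge1$ and $g_j>x$ then\\
3\>\>set the weights of these experts to zero and go to line 1\\
4\>double the weight of every expert naming an index $>j$\\
5\>return $j$
\end{tabbing}
\end{algorithm}

The total weight stays positive. Hence $j$ decreases with each repetition, and an admissible index is returned.

\begin{proposition}\label{prop:game}
Suppose that some expert is sound during the first $A$ rounds. Then at most $\ell+A/250$ of these rounds are missed with respect to it, and these rounds use at most $500\ell+3A$ comparisons.
\end{proposition}

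\begin{proof}
Let $B$ be the number of missed rounds and $F$ the number of executions of line~3. That line never affects the sound expert, whose final weight is therefore $2^B$. Line~3 multiplies the total weight by at most $1-q$. By the maximality of $j$, line~4 multiplies it by at most $1+q$. Thus
\[
 2^B\le 2^\ell(1+q)^A(1-q)^F,
\]
which gives $B+qF\le\ell+2qA$. The number of comparisons is at most $A+F$.
\end{proof}

\section{Construction of the algorithm}\label{sec:algorithm}

We use the parameters
\begin{equation}\label{eq:parameters}
 K=\lceil\log N\rceil,\qquad L=c_0\lceil\log K\rceil,\qquad T=c_1NL,\qquad \ell=LT/32 .
\end{equation}
The positive integers $c_0,c_1$ depend only on $\kappa$, and $c_0$ is a multiple of $32$. They are chosen in Section~\ref{sec:analysis}, where the experts are also specified. We take $N$ so large that $K\ge2$ and $8T\le N^2$.

\subsection{Local searches}

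\paragraph{Labels.}
Whenever a node receives its first tentative value, or a strictly smaller one, we say that a new \emph{label} is created at this node. A label is named by its node and its serial number at that node. The newest label of a node is its \emph{current} label. A label is \emph{open} until it is scanned, as described below, or replaced by a newer one. At the start, every head of a constant rule gets an \emph{initial} label, whose value is the least of its constants.

\paragraph{Searches.}
The open labels are partitioned among \emph{searches}. A search is \emph{founded} with one label, its \emph{founding label}, and is \emph{alive} until it ends. It has a counter called its \emph{size}, initially zero. Its \emph{leading label} is its label of least value, with ties broken by order of creation. The value of this label is the \emph{key} of the search.

\begin{algorithm}\textsc{Scan}$(S)$
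\upshape
\begin{tabbing}
100\=mm\=mm\=mm\=\kill
1\>remove the leading label from $S$, and let $y$ be its node\\
2\>increase the size of $S$ by one\\
3\>if the previous scan at $y$ was made by a search $S'\ne S$ that is alive then\\
4\>\>move the labels of $S'$ to $S$, add its size to that of $S$, and end $S'$\\
5\>for each rule that has $y$ as a tail and whose tails all have labels\\
6\>\>evaluate the rule at the current labels\\
7\>\>if the head has no label, or the result is below its current label, then\\
8\>\>\>remove the old label from its search, if it is open\\
9\>\>\>create a new label at the head and put it into $S$\\
10\>if the size of $S$ is at least $K$ then\\
11\>\>end $S$ and found a new search with each of its labels\\
12\>end every search that has no labels
\end{tabbing}
\end{algorithm}

We say that $S$ \emph{scans} the label in line~1, \emph{absorbs} $S'$ in line~4, and is \emph{dissolved} in line~11. After an absorption, the scans of $S'$ are counted in the size of $S$, but they are still said to have been made by $S'$.

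A search that has made no scan cannot be absorbed. Consequently a founding label can be scanned only by its own search, and only as the first scan of that search. Sizes stay below $2K$, so a search contains fewer than $4K$ labels. We keep these in a binomial heap \cite{Vuillemin}. Insertion, deletion, union and finding the minimum then take $O(\log K)$ comparisons each.

An \emph{episode} of a search begins when the search is founded, after each of its scans, and whenever another search removes its leading label. It lasts until the next episode begins or the search ends. The leading label is fixed during an episode.

\subsection{The coarse queue}

\paragraph{Entries and posts.}
The searches are coordinated by a sorted list $\cQ$ of \emph{entries}, each of which has a value. We order all entries ever inserted by value, and entries of equal value by time of insertion. This total order is denoted by $\prec$. Some entries are designated as \emph{posts}. They divide the other entries of $\cQ$ into \emph{gaps}, including one before the first post and one after the last. When a gap reaches $2K+1$ entries, its middle entry becomes a post.

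A living search is either \emph{awake} or \emph{attached} to an entry whose value is at most its key. New searches are awake, and a scan leaves a surviving search awake. The only way to become attached is to take a \emph{turn}.

\begin{algorithm}\textsc{Turn}$(S)$
\upshape
\begin{tabbing}
100\=mm\=mm\=\kill
1\>let $x$ be the key of $S$, and $g_1,\dots,g_p$ the values of the posts in $\cQ$\\
2\>$j:=\textsc{Predict}(x;g_1,\dots,g_p)$\\
3\>if $j<p$ and $g_{j+1}\le x$ then attach $S$ to post $j+1$\\
4\>else insert a new entry of value $x$ into $\cQ$ and attach $S$ to it
\end{tabbing}
\end{algorithm}

In line~4 the gap of the new entry is known, so the insertion takes $O(\log K)$ comparisons. An entry stays in $\cQ$ until it is removed from the front, even if the searches attached to it have ended.

\paragraph{The main loop.}
A search must take $L$ turns with the same leading label before it may scan that label.

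\begin{algorithm}\label{alg:main}\textsc{Coarse Dijkstra}
\upshape
\begin{tabbing}
100\=mm\=mm\=mm\=\kill
1\>found a search with each initial label, and let $\cQ$ be empty\\
2\>while some search is alive\\
3\>\>if no search is awake then\\
4\>\>\>remove the first entry of $\cQ$ and wake the searches attached to it\\
5\>\>else\\
6\>\>\>let $S$ be the awake search that was founded first\\
7\>\>\>if $S$ has taken $L$ turns in its present episode then \textsc{Scan}$(S)$\\
8\>\>\>else \textsc{Turn}$(S)$
\end{tabbing}
\end{algorithm}

\begin{proposition}\label{prop:basic}
The following statements hold for any choice of experts.
\begin{enumerate}
\item[(i)] The key of a search never decreases, and no search scans twice at the same node. The key of an absorbed search is larger than the value scanned by its absorber.
\item[(ii)] When an entry is removed, its value is a lower bound for all open labels and all future labels. In the order $\prec$ it precedes all remaining and all future entries.
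\item[(iii)] If the algorithm stops, the current labels have the values $V(y)$, and $V(y)=\infty$ at the nodes without labels.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove (i) by induction along the run. Removing labels cannot decrease a key. Suppose that $S$ scans a label of value $x$ at $y$. The labels it creates have values at least $x$ by \eqref{eq:superior}. A search that scanned at $y$ before did so with a value larger than $x$. If that search is alive, its key is thus larger than $x$, and it is not $S$. This proves (i), and it shows that attachments remain valid.

When the first entry is removed, every living search is attached. Hence the value of this entry is a lower bound for the open labels, and by \eqref{eq:superior} for all future labels. Every future entry has the value of such a label, which proves (ii).

At termination every current label has been scanned. Consider a rule whose tails all have labels. It was evaluated at their final values when the last of these was scanned, or at the start if it is a constant rule. The label of its head is at most the result. By monotonicity and induction, every derivable value is at least the final label of its node. Since the value of each label is derivable, (iii) follows.
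\end{proof}

\section{Complexity analysis}\label{sec:analysis}

A scan is wasted if its node is later scanned with a smaller value. We will exhibit an expert that advises every search to wait for the searches that will repeat its work. If this advice is mostly followed, successive searches through a node tend to be longer and longer, and so there can be only few of them.

Fix an input. In this section, \emph{the run} means the execution of Algorithm~\ref{alg:main} up to and including its $T$-th scan, or the whole execution if it has fewer scans. All statements about the future refer to this run.

\subsection{Elementary counts}

For a search that is never absorbed, we call the set of scans counted in its final size a \emph{family}, provided that this set is nonempty. The families partition the scans, and each has fewer than $2K$ members. The family of a dissolved search has at least $K$ members.

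\begin{proposition}\label{prop:counts}
The run has at most $3T$ labels, $7LT$ turns, $8T$ entries, $8T/K$ posts and $T/K$ dissolved searches. In particular, it is finite.
\end{proposition}

\begin{proof}
There are at most $N+2T\le3T$ labels. Each founds at most one search and is replaced at most once. Hence there are at most $3T+T+3T=7T$ episodes, each with at most $L$ turns.

Suppose that a search inserts two entries in one episode. The first of them, which has the value of the leading label, was removed in between. By Proposition~\ref{prop:basic}(ii), no open or future label is smaller. Thus the leading label is never replaced, and by Proposition~\ref{prop:basic}(i) the search cannot be absorbed during this episode. The episode can end only with the scan of this label, which is the last label of its node. There are consequently at most $N$ such episodes, and at most $7T+NL\le8T$ entries.

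Consider the sum of $\max\{0,|G|-K\}$ over the gaps $G$. An insertion raises it by at most one, a removal does not raise it, and the creation of a post lowers it by $K+1$. This bounds the number of posts. The bound on dissolved searches holds because their families are disjoint. Finally, each pass through the main loop is a scan, a turn or the removal of an entry.
\end{proof}

\subsection{The advice}

\begin{definition}
Consider a turn of a search $S$. A label is \emph{held} by $S$ if it is the leading label of $S$ or has been scanned by $S$. A search $P$ is a \emph{pursuer} at this turn if, at some time in the run, it scans a label that lies at the same node as a held label and is newer than it. We call such a scan a \emph{pursuing scan}.
\end{definition}

Every pursuing scan lies in the future. Indeed, no label newer than the leading label exists at its node yet. At a node where $S$ has scanned, the next scan would have absorbed $S$. Hence a pursuer is either alive or not yet founded. By Proposition~\ref{prop:basic}(i), its keys up to the pursuing scan are all strictly smaller than the present key $x$ of $S$.

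We associate an entry $e(P)$ with a pursuer $P$ as follows.
\begin{itemize}
\item If $P$ is attached, then $e(P)$ is the entry to which it is attached.
\item If $P$ is not yet founded, then $e(P)$ is the last entry removed before $P$ is founded, if there is one. This entry need not exist yet.
\item In all other cases $e(P)$ is undefined.
\end{itemize}
The \emph{advice} at this turn is the index of the last post $g$ in $\cQ$ such that $g\preceq e(P)$ for some pursuer $P$. It is $0$ if there is no such post. A turn is \emph{missed} if \textsc{Predict} returns an index smaller than the advice.

\begin{proposition}\label{prop:wait}
The advice is always admissible. Suppose that a turn of $S$ is not missed and that $S$ is subsequently woken. Let $P$ be a pursuer at this turn with a pursuing scan that occurs after $S$ is woken. Then $P$ takes a turn between the turn of $S$ and the waking of $S$.
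\end{proposition}

\begin{proof}
Whenever $e(P)$ is defined, its value is less than $x$. For an attached pursuer this value is at most its key. For a future pursuer it is at most the value of its founding label, by Proposition~\ref{prop:basic}(ii). This proves admissibility.

Suppose that the turn is not missed. Then $S$ is attached either to a post later than the advised one, or to a new entry of value $x$. In both cases this entry $e$ satisfies $e(P)\prec e$ for every pursuer $P$ for which $e(P)$ is defined. By Proposition~\ref{prop:basic}(ii), $e(P)$ is removed before $e$.

It follows that the given pursuer $P$ is awake at some moment between the turn and the removal of $e$. Either it is awake already, or it is woken by the removal of $e(P)$, or it is founded in this interval. When $e$ is removed, $P$ is still alive and no search is awake. Thus $P$ has taken a turn in between.
\end{proof}

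The advice depends on the future of the run. We now show that a short string determines it. By the \emph{history} we mean the sequence of operations performed so far and the outcomes of the comparisons. It determines the searches, their labels and attachments, and the order of the entries in $\cQ$. Reading it requires no operation on values.

\begin{proposition}\label{prop:code}
There are a constant $c$, depending only on $\kappa$, and a decoding procedure with the following property. For every run there is a string of at most $cT\log K$ bits from which, together with the heads and tails of the rules and the history, the procedure computes the advice at every turn. The procedure does not depend on the choice of experts.
\end{proposition}

\begin{proof}
We describe the string in four parts, and we identify each scan with the label scanned.

\emph{Labels and their parents.} Record the number of labels at each node in unary. For each label, record whether it is initial, whether it is a founding label, and whether it is scanned. If it is not initial, record which of the at most two rules created it, and which tail was being scanned at that time. If it is scanned, record which of the at most two rules then created a label, and whether an absorption took place. This takes $O(T)$ bits.

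The \emph{parent} of a noninitial label is the scan that created it. The recorded data determine all parents. Indeed, the $i$-th label created by a rule $e$ during scans at a node $z$ has as its parent the $i$-th scan at $z$ in which $e$ created a label.

\emph{Families and searches.} Join every scanned label that is not a founding label to its parent. Join every scan with an absorption to the preceding scan at the same node. We claim that the connected components of this graph are the families.

A label that is not a founding label is put into the search that creates it, and it moves only through absorptions. Thus its parent is counted in the size of the search that scans it. Both kinds of edges therefore stay within a family. Conversely, the scans counted in the size of a search are connected, by induction along the run. Each scan after the first is joined to its parent, and an absorption joins two connected sets. This proves the claim.

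For each scan, record the founding label of the search that makes it. This label belongs to the same family, so $\lceil\log 2K\rceil$ bits suffice. The decoder now knows which search scans each label. From the history it can therefore list the pursuers at any turn and tell which of them have been founded.

\emph{Times of founding.} For each family, record whether it belongs to a dissolved search. If so, record the rank in the order $\prec$ of the last entry removed before the dissolution, or zero if there is none. A search whose founding label is not initial is founded at the dissolution belonging to the family of that label's parent. Hence the decoder knows the rank of $e(P)$ for every pursuer not yet founded.

\emph{Posts.} Record the ranks of all posts in the order $\prec$, listed in the order in which they became posts. For a future pursuer $P$, the decoder can now find the last post $g\preceq e(P)$ in $\cQ$ by comparing ranks. For an attached pursuer it reads this post from the history. This determines the advice.

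By Proposition~\ref{prop:counts}, the last two parts contain at most $9T/K$ ranks. Since $8T\le N^2$, each takes at most $2K+1$ bits. These parts therefore have length $O(T)$, and the whole string has length $O(T\log K)$. The implied constants do not depend on $c_0$ or $c_1$.
\end{proof}

We can now complete the definition of the algorithm. The experts are the $2^\ell$ strings of $\ell$ bits. A string that begins with $0$ always names the index $0$. Any other string names the result of the decoding procedure applied to its remaining bits. Surplus bits are ignored, and the expert names $0$ if decoding fails. We choose $c_0$ so large that $\ell\ge cT\log K+1$.

This set of experts is fixed before any value is seen. For the resulting run, Proposition~\ref{prop:code} provides an expert that names the advice at every turn, and this expert is sound by Proposition~\ref{prop:wait}. By Propositions~\ref{prop:game} and~\ref{prop:counts},
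\begin{equation}\label{eq:missed}
 \#\{\text{missed turns}\}\le\frac{LT}{32}+\frac{7LT}{250}\le\frac{LT}{16},
\end{equation}
and \textsc{Predict} makes $O(LT)$ comparisons during the run.

\subsection{The number of scans}

\begin{proposition}\label{prop:scans}
If $c_1$ is a sufficiently large absolute constant, Algorithm~\ref{alg:main} stops after fewer than $T$ scans.
\end{proposition}

\begin{proof}
Assume that the run has $T$ scans. For a search $S$, let $t(S)$, $a(S)$ and $b(S)$ be the numbers of its own scans, turns and missed turns. Note that $t(S)\le K$. Call $S$ \emph{regular} if
\[
 t(S)\ge1,\qquad a(S)\le28Lt(S),\qquad b(S)\le Lt(S)/4 .
\]
There are at most $7LT$ turns, so the searches that violate the second condition make at most $T/4$ scans. By \eqref{eq:missed}, the same holds for those that violate the third. Thus the regular searches make at least $T/2$ scans. Call the first $\lceil t(S)/2\rceil$ scans of a regular search $S$ \emph{early}. There are at least $T/4$ early scans. We show that only $O(\log K)$ of them occur at any one node.

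Let $\sigma_1,\dots,\sigma_p$ be the early scans at a node $y$, in order of time. Let $S_i$ be the search that makes $\sigma_i$, and put $t_i=t(S_i)$. Let $I_i$ be the part of the run from the beginning of the episode that ends with $\sigma_i$ up to the last scan of $S_i$.

The search $S_i$ ends at the latest during the next scan at $y$, so $I_i$ ends before $\sigma_{i+1}$. The label of $\sigma_{i+2}$ is created after $\sigma_{i+1}$, so $I_{i+2}$ begins after $\sigma_{i+1}$. Hence the intervals $I_i$ whose indices have the same parity are disjoint.

Since $\sigma_i$ is early, $I_i$ contains at least $t_i/2$ episodes of $S_i$ that end with a scan. Each of these has $L$ turns. By regularity, $I_i$ therefore contains at least $Lt_i/4$ turns of $S_i$ that are not missed. After each of them, $S_i$ is woken within $I_i$. At each of them, $S_i$ holds the label of $\sigma_i$.

For $j>i$, the search $S_j$ is thus a pursuer at all these turns, and its pursuing scan $\sigma_j$ occurs after $I_i$. By Proposition~\ref{prop:wait}, $S_j$ takes at least $Lt_i/4$ turns during $I_i$. We sum this over the even or over the odd indices $i<j$, whichever gives more, and obtain
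\[
 28Lt_j\ \ge\ a(S_j)\ \ge\ \frac L8\sum_{i<j}t_i .
\]
The partial sums $s_j=t_1+\dots+t_j$ therefore satisfy $s_j\ge(1+\frac1{224})s_{j-1}$. We also have $s_1\ge1$ and $s_{p-1}\le224t_p\le224K$. It follows that $p\le c_2\log K$ for an absolute constant $c_2$.

Summing over the nodes gives $T/4\le c_2N\log K\le c_2NL$. This contradicts \eqref{eq:parameters} if $c_1>4c_2$. The run thus has fewer than $T$ scans, so it is the whole execution. It is finite by Proposition~\ref{prop:counts}.
\end{proof}

These estimates combine to give our main result.

\begin{theorem}\label{thm:main}
Fix $\kappa$. For every system of $m\ge4$ rules as in Section~\ref{sec:problem}, the values $V(y)$ of all nodes can be determined deterministically with
\[
 O\bigl(m(\log\log m)^2\bigr)\ \text{comparisons}\quad\text{and}\quad O(m\log\log m)\ \text{evaluations}.
\]
\end{theorem}

\begin{proof}
Algorithm~\ref{alg:main} stops by Proposition~\ref{prop:scans}, and its output is correct by Proposition~\ref{prop:basic}(iii). It makes at most $2N+2T$ evaluations.

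The initialization takes $O(N)$ comparisons. The scans, including all heap operations, take $O(T\log K)$. By Proposition~\ref{prop:counts}, so do the insertions into $\cQ$. Line~3 of \textsc{Turn} takes at most $7LT$ comparisons, and \textsc{Predict} takes $O(LT)$. The assertion follows from $L=O(\log\log N)$, $T=O(N\log\log N)$ and $N=O(m)$.
\end{proof}

\begin{remark}
The algorithm is a single explicit procedure, but it maintains a weight for each of $2^\ell$ experts. Its total running time is bounded by $2^{O(m(\log\log m)^2)}$. We do not know whether the counts in Theorem~\ref{thm:main} can be achieved in polynomial time. Nor do we know whether $O(m)$ operations, the trivial lower bound, suffice.
\end{remark}

\section{Application to graphs and games}\label{sec:applications}

Consider a directed graph without parallel edges in which every node is reachable from the source. Then $n-1\le m\le n^2$, and the encoding from Section~\ref{sec:problem} gives the result announced in the introduction.

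\begin{corollary}
The distances from a source in a directed graph with arbitrary nonnegative real weights can be determined with $O(m(\log\log n)^2)$ comparisons and $O(m\log\log n)$ additions. In particular, for every $\varepsilon>0$ the comparison-addition complexity of the problem is $o(m(\log n)^\varepsilon)$.
\end{corollary}

Next consider a hypergraph whose hyperedges $(y,Z)$ have nonempty node sets $Z$ and weights $w(y,Z)\ge0$. From a node $y$, a controller chooses a hyperedge $(y,Z)$ and pays its weight. An opponent then chooses the next node in $Z$. The least cost with which the controller can force the play into a given target set is zero on that set, and elsewhere it satisfies
\[
 V(y)=\min_{(y,Z)}\Bigl\{w(y,Z)+\max_{z\in Z}V(z)\Bigr\}.
\]
This is the discrete problem that arises in \cite{GJ}. Let $M$ be the number of nodes plus the sum of the cardinalities $|Z|$.

\begin{corollary}
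The values of this game can be determined with $O(M(\log\log M)^2)$ comparisons and additions. The same holds for shortest hyperpaths in which the maximum over $Z$ is replaced by the sum.
\end{corollary}

\begin{proof}
Give each target node the constant rule $0$. Compute each maximum or sum by a binary tree of rules with two tails, followed by a rule that adds the weight. On $[0,\infty)$ these $O(M)$ rules are nondecreasing and satisfy \eqref{eq:superior}. Each evaluation takes at most one comparison or addition, so Theorem~\ref{thm:main} applies with $\kappa=2$.
\end{proof}

\begin{remark}
The case $\kappa=1$ also covers earliest arrival times in networks with time-dependent nonnegative travel times, provided that a later departure never leads to an earlier arrival.
\end{remark}

\appendix
\section{Reduction to bounded degree}

Discard the nodes that occur in no rule; their value is $\infty$. Give each rule a private new head node and private new tail nodes. For every original node $y$, introduce two binary trees whose edges are rules with one tail and the identity function. The first leads from the private heads of the rules that had head $y$ to the node $y$. The second leads from $y$ to the private tails that replace it.

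The derivable values at the original nodes are unchanged. There are $O(m)$ nodes, and each is the head of at most two rules and a tail of at most two rules. The construction uses no operation on values.

\end{document}
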